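\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}

\title{On Hermitian manifolds with constant holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A long-standing conjecture says that a compact Hermitian manifold with constant
Chern holomorphic sectional curvature $c$ is K\"ahler if $c\neq 0$ and Chern flat
if $c=0$. We prove it for $c\leq 0$, in all dimensions and for all Hermitian
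metrics, on every compact complex manifold that admits a K\"ahler metric. On an
arbitrary compact complex manifold, we show that $c^n$ times the volume is a
universal multiple of the top Segre number. This excludes $c\neq 0$ for all metrics
on manifolds with vanishing Chern numbers, and it shows that a balanced metric of
constant curvature on $\mathbb{P}^n$ is a Fubini--Study metric. An example in
dimension seven shows that the K\"ahler assumption cannot be dropped when $c=0$.
\end{abstract}

\subjclass[2020]{53C55 (Primary), 32Q05, 32Q20 (Secondary)}
\keywords{Holomorphic sectional curvature, Chern connection, K\"ahler--Einstein
metric, Segre number, balanced metric, Bismut torsion parallel}

\maketitle
\tableofcontents

\section{Introduction}

For a K\"ahler metric, the holomorphic sectional curvature determines the whole
curvature tensor. If it is constant and the metric is complete, the universal cover
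is the complex projective space, the complex Euclidean space or the complex ball.
For a general Hermitian metric this argument breaks down. The Chern curvature $R$
lacks the K\"ahler symmetries, and the holomorphic sectional curvature
\[ H(X)=R_{X\overline{X}X\overline{X}}\,/\,|X|^4 \]
sees only its symmetric part. The remaining part is a derivative of the torsion.
The following conjecture, which goes back to the work of Balas and Gauduchon
\cite{Balas,BG}, predicts that compactness makes up for the missing information.

\begin{conjecture}\label{conj}
Let $(M^n,g)$ be a compact Hermitian manifold with $H$ equal to a constant $c$. If
$c\neq 0$, then $g$ is K\"ahler. If $c=0$, then $g$ is Chern flat.
\end{conjecture}

For $n=2$ this was proved in \cite{BG} when $c\leq 0$, and by Apostolov, Davidov and
Mu\v{s}karov \cite{ADM} in general. In higher dimensions it has mostly been studied
for metrics whose torsion has a special form, for instance on twistor spaces
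\cite{DGM}, locally conformally K\"ahler manifolds \cite{CCN,CL}, nilmanifolds
\cite{LZ} and balanced threefolds \cite{CL}. A major testing ground has been the class
of {\em Bismut torsion parallel} ({\em BTP}) metrics of Zhao and Zheng \cite{ZZ}. It
was treated by Chen and Zheng \cite{CZ}, H.~Wang \cite{HW}, and Q.~Wang and Zheng
\cite{WZ}.

In this article the hypotheses are placed on the complex manifold instead of the
torsion. The main result is the following.

\begin{theorem}\label{main}
Let $M^n$ be a compact complex manifold that admits a K\"ahler metric. Let $g$ be any
Hermitian metric on $M$ with constant holomorphic sectional curvature $c\leq 0$. Then
$g$ is K\"ahler. Hence $(M,g)$ is a quotient of the complex hyperbolic space if $c<0$,
and a finite quotient of a flat complex torus if $c=0$.
\end{theorem}

No relation is assumed between $g$ and the K\"ahler metric. In particular,
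Conjecture \ref{conj} holds for $c\leq 0$ on all projective manifolds. Since $H<0$
implies Kobayashi hyperbolicity, a counterexample with $c<0$ would have to be a
compact hyperbolic manifold with no K\"ahler metric. We know of no such manifold.

For $c<0$, the proof compares $g$ with a K\"ahler--Einstein metric, so we first need
such a metric to exist. Wu and Yau \cite{WY} and Tosatti and Yang \cite{TY} proved
that a K\"ahler metric with $H<0$ forces the canonical bundle $K_M$ to be ample. For
Hermitian metrics on K\"ahler manifolds, ampleness was obtained by Yang and Zheng
\cite{YZ} under the stronger assumption of negative real bisectional curvature, and by
Broder and Stanfield \cite{BS} for pluriclosed metrics. Tang \cite{Tang} showed that
$H\leq 0$ suffices for $K_M$ to be nef. We will show that $H<0$ suffices for ampleness,
with a sharp estimate. Below, $\omega$ and $\omega_0$ are the K\"ahler forms of $g$
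and $g_0$.

\begin{theorem}\label{ample}
Let $M^n$ be a compact K\"ahler manifold and $g$ a Hermitian metric on $M$ with $H<0$.
Then $K_M$ is ample. Moreover, scale $g$ so that $H\leq -\frac{2}{n+1}$, and let $g_0$
be the K\"ahler--Einstein metric with $\Ric(\omega_0)=-\omega_0$. Then
\begin{equation}\label{stab}
\int_M |g-g_0|^2_{g_0}\,\omega_0^n\ \leq\ n(n+1)\int_M(\omega_0-\omega)\wedge\omega_0^{n-1}.
\end{equation}
\end{theorem}

Thus an upper bound on $H$ makes $g$ smaller than $g_0$ on average. We will see that
a lower bound on $H$ makes it larger on average, and Theorem \ref{main} for $c<0$
follows by playing the two against each other.

Our second main result needs neither a K\"ahler metric nor a sign on $c$. Define the
Segre classes by $1+s_1+s_2+\cdots=(1-c_1+c_2-\cdots)^{-1}$, so that $s_2=c_1^2-c_2$
and $s_3=c_1^3-2c_1c_2+c_3$. The Chern number $s_n(M)$ is the {\em top Segre number}.
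For example, $s_n(\mathbb{P}^n)=\binom{2n}{n}$.

\begin{theorem}\label{volume}
Let $(M^n,g)$ be a compact Hermitian manifold whose holomorphic sectional curvature
is pointwise constant, that is, $H=c$ for a function $c$ on $M$. Then
\[ s_n(M)\ =\ \binom{2n}{n}\int_M\Big(\frac{c}{4\pi}\Big)^{n}\omega^n . \]
\end{theorem}

For K\"ahler metrics this is an instance of Hirzebruch proportionality. What is
unexpected is that the part of $R$ not controlled by $H$ drops out. The formula gives
an obstruction that applies to all Hermitian metrics at once.

\begin{corollary}\label{cor}
If $s_n(M)=0$, then the compact complex manifold $M^n$ carries no Hermitian metric
with non-zero constant holomorphic sectional curvature. This applies to:
\begin{enumerate}
\item any manifold with a finite cover that has a nowhere zero holomorphic vector
field, in particular any manifold that admits a non-balanced BTP metric, and any
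balanced BTP threefold of middle type in the sense of \cite{ZZ};
\item any compact quotient $\Gamma\backslash G$ of a Lie group with a left-invariant
complex structure.
\end{enumerate}
\end{corollary}

The metric here is not required to be {\em BTP} or invariant. The volume formula also
gives information when $c>0$.

\begin{theorem}\label{fano}
Let $M^n$ be a Fano manifold with a balanced metric $g$ of constant holomorphic
sectional curvature. Then
\[ \binom{2n}{n}\,c_1^n(M)\ \leq\ (n+1)^n\,s_n(M), \]
and if equality holds then $g$ is K\"ahler. In particular, every balanced metric of
constant holomorphic sectional curvature on $\mathbb{P}^n$ is a Fubini--Study metric.
\end{theorem}

For instance, the flag threefold, which underlies the Wallach threefold of \cite{ZZ},
has $c_1^3=48$ and $s_3=6$. So it carries no balanced metric of constant holomorphic
sectional curvature.

Finally, some assumption on $M$ is needed in Theorem \ref{main} when $c=0$, even if
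one only asks for Chern flatness. In other words, the second half of Conjecture
\ref{conj} fails in general.

\begin{proposition}\label{example}
For each $n\geq 7$ there is a compact Hermitian manifold of dimension $n$ with $H=0$
and $R\neq 0$.
\end{proposition}

The underlying sevenfolds are the compact quotients of the complex sphere found by
Kobayashi and Yoshino \cite{KY}. We include the short curvature computation to show
the limits of Theorem \ref{main}, and make no claim of priority for it.

We stress that the first half of Conjecture \ref{conj} is not fully settled here. We
do not decide the case $c<0$ on non-K\"ahler manifolds with $s_n\neq 0$, nor the case
$c>0$ beyond Corollary \ref{cor} and Theorem \ref{fano}.

The article is arranged as follows. In \S\ref{PRE} we fix notation and state the known
results that we use. In \S\ref{INT} we derive two integral formulae, and in
\S\ref{NEG} we use them to prove Theorems \ref{ample} and \ref{main}. In \S\ref{VOL} we
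prove Theorem \ref{volume} and Corollary \ref{cor}. The Fano case is treated in
\S\ref{FANO}, and the sevenfold in \S\ref{SEVEN}.

\section{Preliminaries}\label{PRE}

All manifolds are connected, and $n\geq 2$. Let $(M^n,g)$ be a Hermitian manifold. In
local holomorphic coordinates, $\omega=\sqrt{-1}\sum g_{i\bar j}\,dz_i\wedge d\bar z_j$.
The Chern connection has Christoffel symbols
$\Gamma^j_{ik}=\sum_q g^{\bar qj}\partial_ig_{k\bar q}$ and curvature
\begin{equation}\label{curv}
R_{i\bar jk\bar\ell}\,=\,-\sum_p g_{p\bar\ell}\,\partial_{\bar j}\Gamma^p_{ik}
\,=\,-\partial_i\partial_{\bar j}g_{k\bar\ell}
+\sum_{p,q}g^{\bar qp}\,\partial_ig_{k\bar q}\,\partial_{\bar j}g_{p\bar\ell}.
\end{equation}
As in \cite{ZZ}, the torsion components are
$T^j_{ik}=\frac12(\Gamma^j_{ik}-\Gamma^j_{ki})$. The torsion $1$-form $\eta$ has
components $\eta_k=\sum_iT^i_{ik}$ and satisfies
$\partial\omega^{n-1}=-2\eta\wedge\omega^{n-1}$. The metric is balanced if $\eta=0$.

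For a smooth positive volume form $\nu$, let
$\Ric(\nu)=-\sqrt{-1}\,\partial\dbar\log\nu$, which represents $2\pi c_1(M)$. We write
$\Ric(\omega)$ for $\Ric(\omega^n)$. Under a unitary frame, the two scalar curvatures
of $g$ are
\[ s=\sum_{i,k}R_{i\bar ik\bar k}=\tr_g\Ric(\omega),\qquad
\hat s=\sum_{i,k}R_{i\bar kk\bar i}. \]

For a $(1,0)$-form $a=\sum a_k\,dz_k$, put
$\delta a=\sum g^{\bar jk}\partial_{\bar j}a_k$. By \eqref{curv}, for any function $u$
we have
\begin{equation}\label{delta}
\delta\eta=\tfrac12(s-\hat s),\qquad
\delta(\partial u)=\tr_g(\sqrt{-1}\,\partial\dbar u).
\end{equation}
When $M$ is compact, Stokes' theorem applied to $a\wedge\omega^{n-1}$ gives
\begin{equation}\label{stokes}
\int_M\delta a\ \omega^n=2\int_M\langle a,\overline{\eta}\rangle\,\omega^n,
\qquad\text{where }\ \langle a,\overline\eta\rangle=\sum g^{\bar jk}a_k\overline{\eta_j}.
\end{equation}

Let $d\sigma$ be the invariant probability measure on the unit sphere $S\subset\C^n$.
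We will use Berger's averaging formula
\begin{equation}\label{berger}
\int_S\xi_i\overline{\xi}_j\xi_k\overline{\xi}_\ell\,d\sigma
=\frac{\delta_{ij}\delta_{k\ell}+\delta_{i\ell}\delta_{kj}}{n(n+1)}.
\end{equation}
It shows that $s+\hat s=n(n+1)c$ whenever $H=c$.

If $H\leq 0$, then $M$ contains no rational curve. Indeed, for a holomorphic map
$f:\mathbb{P}^1\to M$, the function $|f'|^2$ on $\C$ satisfies
$\partial_t\partial_{\bar t}|f'|^2=|\nabla_tf'|^2-R_{f'\overline{f'}f'\overline{f'}}\geq 0$
and tends to zero at infinity, so it vanishes.

We will use the following known results on a compact K\"ahler manifold $M^n$.
\begin{enumerate}[(A)]
\item If $M$ contains no rational curve, then $K_M$ is nef. For projective $M$ this is
Mori's theorem. In general it follows from Ou \cite{Ou} and Cao and H\"oring
\cite[Theorem 1.3]{CH}, as explained in \cite{Tang}.
\item If $M$ contains no rational curve, $K_M$ is nef and $K_M^n>0$, then $K_M$ is
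ample. Indeed, $K_M$ is big, so $M$ is projective of general type, and one applies
\cite[Lemma 2.1]{DT}.
\item (Aubin \cite{Aubin}, Yau \cite{Yau}.) If $\alpha$ is a closed real $(1,1)$-form and
$[\alpha]-2\pi c_1(M)$ is a K\"ahler class, then this class contains a K\"ahler form
$\omega_0$ with $\Ric(\omega_0)=-\omega_0+\alpha$.
\item (Yau \cite{Yau}.) Given a smooth positive volume form $\nu$, every K\"ahler class
contains a K\"ahler form whose top power is a constant multiple of $\nu$. In
particular, $M$ has a Ricci flat K\"ahler metric if $c_1(M)=0$ in $H^2(M,\mathbb{R})$.
\end{enumerate}

\section{Two integral formulae}\label{INT}

The first formula compares $g$ with an arbitrary volume form. It is in the spirit of
the scalar curvature computations of \cite{Balas} and \cite{Yang}. The weight $e^{-2u}$
is chosen so that all the torsion terms combine into a square.

\begin{lemma}\label{lower}
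Let $(M^n,g)$ be a compact Hermitian manifold and $\nu$ a smooth positive volume form.
Write $\omega^n=e^u\nu$. Then
\[ \int_Me^{-2u}\Big(\tr_g\Ric(\nu)-\frac{s+\hat s}{2}\Big)\,\omega^n
\ =\ 2\int_Me^{-2u}\,|\eta+\partial u|^2\,\omega^n\ \geq\ 0. \]
\end{lemma}

\begin{proof}
Let $a=\eta+\partial u$. Since $\Ric(\nu)=\Ric(\omega)+\sqrt{-1}\,\partial\dbar u$, the
expression in parentheses equals $\delta a$ by \eqref{delta}. We have
\[ e^{-2u}\,\delta a=\delta(e^{-2u}a)+2e^{-2u}\langle a,\dbar u\rangle . \]
By \eqref{stokes}, the integral of the right hand side is
$2\int_Me^{-2u}\langle a,\overline\eta+\dbar u\rangle\,\omega^n$, as claimed.
\end{proof}

The second formula compares $g$ with a K\"ahler metric $g_0$. Denote by $R^0$ the
curvature of $g_0$. Indices after a vertical bar stand for covariant derivatives with
respect to $g_0$, and components are taken under a $g_0$-unitary frame. Computing in
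normal coordinates of $g_0$, we get from \eqref{curv}
\begin{eqnarray}
&& g_{k\bar\ell|i\bar j}\ =\ -R_{i\bar jk\bar\ell}+\sum_pR^0_{i\bar jk\bar p}\,g_{p\bar\ell}
+\sum_{p,q}g^{\bar qp}\,g_{k\bar q|i}\,\overline{g_{\ell\bar p|j}}, \label{hess}\\
&& g_{k\bar\ell|i\bar j}-g_{k\bar\ell|\bar ji}\ =\
\sum_p\big(R^0_{i\bar jk\bar p}\,g_{p\bar\ell}-R^0_{i\bar jp\bar\ell}\,g_{k\bar p}\big).
\label{ricci}
\end{eqnarray}
Let us introduce the notation
\[ P_{ik\bar q}=\tfrac12\big(g_{k\bar q|i}+g_{i\bar q|k}\big),\qquad
|P|^2=\sum g^{\bar qp}P_{ik\bar q}\overline{P_{ik\bar p}},\qquad
\langle\Ric(\omega_0),\omega\rangle=\sum R^0_{i\bar ik\bar p}\,g_{p\bar k}. \]

\begin{lemma}\label{upper}
Let $M^n$ be compact, $g_0$ a K\"ahler metric, and $g$ a Hermitian metric with
$H\leq c$ for a constant $c$. Then
\[ 2\int_M\big(\langle\Ric(\omega_0),\omega\rangle+|P|^2\big)\,\omega_0^n
\ \leq\ c\int_M\big((\tr_{g_0}g)^2+|g|^2_{g_0}\big)\,\omega_0^n . \]
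\end{lemma}

\begin{proof}
In \eqref{hess}, take $(j,\ell)=(i,k)$ and $(j,\ell)=(k,i)$, add the two equations, and
sum over $i$ and $k$. By the K\"ahler symmetries of $R^0$, we get
\[ \sum_{i,k}\big(g_{k\bar k|i\bar i}+g_{k\bar i|i\bar k}\big)
=-\sum_{i,k}\big(R_{i\bar ik\bar k}+R_{i\bar kk\bar i}\big)
+2\langle\Ric(\omega_0),\omega\rangle+2|P|^2 . \]
The left hand side is a divergence for $g_0$, so its integral vanishes. Next, average
the inequality $R_{\xi\bar\xi\xi\bar\xi}\leq c\,|\xi|_g^4$ over the unit sphere of $g_0$.
By \eqref{berger} this gives
\[ \sum_{i,k}\big(R_{i\bar ik\bar k}+R_{i\bar kk\bar i}\big)
\leq c\,\big((\tr_{g_0}g)^2+|g|^2_{g_0}\big), \]
and the lemma follows.
\end{proof}

\begin{remark}
The first of the two contractions is the Chern--Lu formula. Its curvature term
$\sum R_{i\bar ik\bar k}$ is controlled by $H$ when $g$ is K\"ahler, by Royden's lemma
\cite{Royden}, but not in general. This is why real bisectional curvature appears in
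\cite{YZ}. Adding the second contraction destroys the maximum principle, but it leaves
a curvature term that depends only on $H$.
\end{remark}

\section{Non-positive curvature on K\"ahler manifolds}\label{NEG}

We begin with the estimate \eqref{stab}, for a larger class of K\"ahler metrics $g_0$.

\begin{lemma}\label{schwarz}
Let $M^n$ be compact and $g$ a Hermitian metric with $H\leq-\frac{2}{n+1}$. Then
\eqref{stab} holds for every K\"ahler metric $g_0$ with $\Ric(\omega_0)\geq-\omega_0$.
\end{lemma}

\begin{proof}
Let $y=\frac1n\tr_{g_0}g$, so that $\omega\wedge\omega_0^{n-1}=y\,\omega_0^n$. Write
$g=y\,g_0+g'$ with $g'$ trace free. Then
$\langle\Ric(\omega_0),\omega\rangle\geq-ny$ and
\[ (\tr_{g_0}g)^2+|g|^2_{g_0}=n(n+1)y^2+|g'|^2_{g_0}. \]
So Lemma \ref{upper} gives
$\int_M\big(n(n+1)\,y(y-1)+|g'|^2_{g_0}\big)\,\omega_0^n\leq 0$. Since
$y(y-1)=(y-1)^2+(y-1)$, this reads
\[ \int_M\big(n(n+1)(y-1)^2+|g'|^2_{g_0}\big)\,\omega_0^n
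\ \leq\ n(n+1)\int_M(1-y)\,\omega_0^n . \]
The integrand on the left is at least
$n(y-1)^2+|g'|^2_{g_0}=|g-g_0|^2_{g_0}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ample}:}]
We use the continuity path of \cite{WY,TY}, with Lemma \ref{schwarz} in place of the
pointwise Schwarz lemma. By compactness we may scale $g$ so that
$H\leq-\frac{2}{n+1}$. There are no rational curves in $M$, so $K_M$ is nef by (A).

Fix a K\"ahler form $\alpha$ with $\alpha\leq\omega$. For each $t>0$, the class
$t[\alpha]-2\pi c_1(M)$ is K\"ahler. By (C) it contains a K\"ahler form $\omega_t$ with
\[ \Ric(\omega_t)=-\omega_t+t\alpha\ \geq\ -\omega_t . \]
Consider the polynomial $V(t)=(t[\alpha]-2\pi c_1(M))^n$. For $t>0$ we have
$V(t)=\int_M\omega_t^n>0$, and Lemma \ref{schwarz} gives
\[ V'(t)=n\int_M\alpha\wedge\omega_t^{n-1}\ \leq\ n\int_M\omega\wedge\omega_t^{n-1}
\ \leq\ n\,V(t). \]
Hence $(2\pi)^nK_M^n=V(0)\geq e^{-n}V(1)>0$, and $K_M$ is ample by (B). The
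K\"ahler--Einstein metric now exists by (C), and \eqref{stab} holds by Lemma
\ref{schwarz}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}:}]
We treat the two signs separately.

\vspace{0.15cm}
\noindent{\bf Case 1:} $c<0$.
\vspace{0.15cm}

Scale $g$ so that $c=-\frac{2}{n+1}$. Then $s+\hat s=-2n$. By Theorem \ref{ample} there
is a K\"ahler metric $g_0$ with $\Ric(\omega_0)=-\omega_0$. Write
$\omega^n=e^u\omega_0^n$ and $y=\frac1n\tr_{g_0}g$. The inequality of arithmetic and
geometric means gives
\[ y\geq e^{u/n},\qquad \tfrac1n\tr_g\,\omega_0\geq e^{-u/n}. \]
Applying Lemma \ref{lower} with $\nu=\omega_0^n$, we get
\[ 0\ \geq\ \int_Me^{-2u}\big(\tfrac1n\tr_g\,\omega_0-1\big)\,\omega^n
\ \geq\ \int_Me^{-u}\big(e^{-u/n}-1\big)\,\omega_0^n . \]
The functions $e^{-u}-1$ and $e^{-u/n}-1$ have the same sign at each point. Therefore
\[ e^{-u}\big(e^{-u/n}-1\big)\ \geq\ e^{-u/n}-1\ \geq\ 1-e^{u/n}\ \geq\ 1-y . \]
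It follows that
\[ \int_M(\omega_0-\omega)\wedge\omega_0^{n-1}=\int_M(1-y)\,\omega_0^n\leq 0. \]
By \eqref{stab} we conclude that $g=g_0$, so $g$ is K\"ahler.

\vspace{0.15cm}
\noindent{\bf Case 2:} $c=0$.
\vspace{0.15cm}

First we show that $c_1(M)=0$ in $H^2(M,\mathbb{R})$; compare \cite{Tang}. By
Gauduchon's theorem \cite{Gau}, there is a positive function $f$ with
$\partial\dbar(f\omega^{n-1})=0$. Apply Lemma \ref{lower} to $\nu=\sqrt f\,\omega^n$, for
which $e^{-2u}=f$. Since $s+\hat s=0$, we get
\[ \int_M\Ric(\nu)\wedge f\omega^{n-1}\geq 0 . \]
Fix a K\"ahler form $\alpha$. By (A), for each $t>0$ there is a K\"ahler form
$\omega_t=t\alpha-\Ric(\nu)+\sqrt{-1}\,\partial\dbar\phi_t$. It satisfies
\[ \int_M\omega_t\wedge f\omega^{n-1}\leq t\int_M\alpha\wedge f\omega^{n-1}. \]
So the positive forms $\omega_t$ tend to zero in $L^1$ as $t\to 0$. Their classes tend
to $-2\pi c_1(M)$, which therefore vanishes.

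By (D) there is a Ricci flat K\"ahler metric $g_0$. Lemma \ref{upper} now gives $P=0$,
that is,
\begin{equation}\label{killing}
g_{k\bar\ell|i}=-\,g_{i\bar\ell|k}.
\end{equation}
Symmetrize \eqref{hess} in $(i,k)$ and in $(j,\ell)$. The left hand side and the
quadratic term vanish by \eqref{killing}, and the term $R_{i\bar jk\bar\ell}$ vanishes
because $H=0$. What remains is
\[ \sum_p\big(R^0_{i\bar jk\bar p}\,g_{p\bar\ell}+R^0_{i\bar\ell k\bar p}\,g_{p\bar j}\big)=0. \]
Take $j=i$ and sum over $i$. As $g_0$ is Ricci flat, we obtain
$\sum_{i,p}R^0_{i\bar\ell k\bar p}\,g_{p\bar i}=0$. By the K\"ahler symmetries of $R^0$,
the right hand side of \eqref{ricci} then vanishes when we take $j=k$ and sum over $k$.
Thus
\[ \sum_kg_{k\bar\ell|i\bar k}=\sum_kg_{k\bar\ell|\bar ki}. \]
Using this and \eqref{killing}, and integrating by parts twice with respect to
$\omega_0^n$, we find
\begin{eqnarray*}
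-\int_M\sum_{i,k,\ell}|g_{k\bar\ell|i}|^2
&=&\int_M\sum_{i,k,\ell}g_{k\bar\ell|i}\,g_{\ell\bar i|\bar k}
\ =\ -\int_M\sum_{i,k,\ell}g_{k\bar\ell|i\bar k}\,g_{\ell\bar i}\\
&=&-\int_M\sum_{i,k,\ell}g_{k\bar\ell|\bar ki}\,g_{\ell\bar i}
\ =\ \int_M\sum_\ell\Big|\sum_ig_{\ell\bar i|i}\Big|^2\ \geq\ 0.
\end{eqnarray*}
Hence $g$ is parallel with respect to $g_0$, so $d\omega=0$.

In both cases $g$ is a K\"ahler metric of constant holomorphic sectional curvature.
The last sentence of the theorem follows from the classification of complex space
forms and Bieberbach's theorem.
\end{proof}

\begin{remark}
A Moishezon manifold without rational curves is projective \cite{Cas}. So Theorems
\ref{main} and \ref{ample} also hold for Moishezon manifolds.
\end{remark}

\section{The volume formula}\label{VOL}

The proof of Theorem \ref{volume} is pointwise. It rests on the following algebraic
lemma, which is a version of the classical fact that a Cauchy--Fantappi\`e integral
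does not depend on the choice of the Leray section.

\begin{lemma}\label{leray}
Let $q_1,\dots,q_n$ be polynomials on $\C^n$, homogeneous of degree $2$ in $\xi$ and of
degree $1$ in $\overline\xi$. Suppose that $\sum_jq_j\overline\xi_j=c\,|\xi|^4$ for a
constant $c$. Then
\[ \int_S\det\Big(\frac{\partial q_j}{\partial\xi_i}\Big)\,d\sigma=2c^n . \]
\end{lemma}

\begin{proof}
Let $b_j=q_j-c|\xi|^2\xi_j$, so that $\sum_jb_j\overline\xi_j=0$. For $0\leq t\leq1$, put
$q^t_j=c|\xi|^2\xi_j+tb_j$, and let $Q^t$ be the matrix with entries
$Q^t_{ij}=\partial q^t_j/\partial\xi_i$. Differentiating
$\sum_jq^t_j\overline\xi_j=c|\xi|^4$ in $\xi_i$ gives
\begin{equation}\label{eigen}
\sum_jQ^t_{ij}\,\overline\xi_j=2c\,|\xi|^2\,\overline\xi_i .
\end{equation}
If $c=0$, then $\det Q^1=0$ by \eqref{eigen}, and we are done. So assume $c\neq0$.

Let $C_{ij}$ be the cofactor of the entry $Q^t_{ij}$. Since $Q^t$ is a Jacobian matrix in
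the variables $\xi$, we have $\sum_i\partial C_{ij}/\partial\xi_i=0$. Multiplying
\eqref{eigen} by the cofactors, we also get
\[ 2c\,|\xi|^2\sum_iC_{ij}\,\overline\xi_i=(\det Q^t)\,\overline\xi_j . \]
An integration by parts with respect to Lebesgue measure now gives
\begin{eqnarray*}
\frac{d}{dt}\int_{\C^n}(\det Q^t)\,e^{-|\xi|^2}
&=&\int_{\C^n}\sum_{i,j}C_{ij}\,\frac{\partial b_j}{\partial\xi_i}\,e^{-|\xi|^2}
\ =\ \int_{\C^n}\sum_{i,j}C_{ij}\,\overline\xi_i\,b_j\,e^{-|\xi|^2}\\
&=&\int_{\C^n}\frac{\det Q^t}{2c\,|\xi|^2}\Big(\sum_jb_j\overline\xi_j\Big)e^{-|\xi|^2}\ =\ 0.
\end{eqnarray*}
The polynomial $\det Q^t$ is homogeneous of degree $2n$. So its Gaussian integral is a
fixed positive multiple of its integral over $S$, and the latter does not depend on
$t$. On $S$ we have $Q^0_{ij}=c\,(\delta_{ij}+\overline\xi_i\xi_j)$, whose determinant is
$2c^n$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{volume}:}]
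For an $n\times n$ matrix $A$, let $h_n(A)$ be the coefficient of $t^n$ in
$\det(I-tA)^{-1}$. We have
\begin{equation}\label{hn}
h_n(A)=\binom{2n-1}{n}\int_S\Big(\sum_{k,\ell}A_{k\ell}\,\xi_k\overline\xi_\ell\Big)^nd\sigma .
\end{equation}
For diagonal $A$, this follows from
$\int_S|\xi^\mu|^2d\sigma=\frac{(n-1)!\,\mu!}{(2n-1)!}$ for multi-indices $\mu$ of length
$n$. By unitary invariance it holds for all Hermitian $A$, so it is an identity of
polynomials in the entries of $A$. In particular it applies to matrices of $2$-forms.
This is the usual expression of Segre forms as fiber integrals (see for example
\cite{Guler}).

We compute $s_n(M)$ not with the Chern connection, but with its torsion free part. This
is the connection $\nabla'$ on $T^{1,0}M$ whose Christoffel symbols in holomorphic
coordinates are $\frac12(\Gamma^\ell_{ik}+\Gamma^\ell_{ki})$. It need not preserve $g$. If
$\Theta'$ is its curvature matrix, then by Chern--Weil theory
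\[ s_n(M)=\int_Mh_n\Big(\frac{\sqrt{-1}}{2\pi}\,\Theta'\Big). \]
The connection forms of $\nabla'$ are of type $(1,0)$, so $\Theta'$ has no $(0,2)$-part.
Hence only its $(1,1)$-part contributes to the $(n,n)$-form above.

Fix a point, and choose coordinates with $g_{i\bar j}=\delta_{ij}$ there. By
\eqref{curv},
\[ (\Theta'_{k\ell})^{1,1}=\frac12\sum_{i,j}
\big(R_{i\bar jk\bar\ell}+R_{k\bar ji\bar\ell}\big)\,dz_i\wedge d\bar z_j . \]
Put $q_j(\xi)=\sum_{i,k,\ell}R_{i\bar jk\bar\ell}\,\xi_i\xi_k\overline\xi_\ell$. Then
$\sum_jq_j\overline\xi_j=c\,|\xi|^4$ by assumption, and
\[ \sum_{k,\ell}(\Theta'_{k\ell})^{1,1}\,\xi_k\overline\xi_\ell
=\frac12\sum_{i,j}\frac{\partial q_j}{\partial\xi_i}\,dz_i\wedge d\bar z_j . \]
Therefore, by \eqref{hn} and Lemma \ref{leray},
\[ h_n\Big(\frac{\sqrt{-1}}{2\pi}\,\Theta'\Big)
=\binom{2n-1}{n}\frac{\omega^n}{(4\pi)^n}
\int_S\det\Big(\frac{\partial q_j}{\partial\xi_i}\Big)d\sigma
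=\binom{2n}{n}\Big(\frac{c}{4\pi}\Big)^n\omega^n . \]
Integrating over $M$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor}:}]
The first statement is immediate from Theorem \ref{volume}. In case (2), the bundle
$T^{1,0}M$ has a global smooth frame, so all Chern numbers vanish. In case (1) they
vanish by Bott's theorem \cite{Bott}, which says that a compact complex manifold with a
nowhere zero holomorphic vector field has vanishing Chern numbers.

For a non-balanced {\em BTP} metric, the $(1,0)$ vector field dual to $\overline\eta$ is
non-zero and Bismut parallel. By the identity $\sum_r\eta_rT^r_{ij}=0$ of
\cite[\S5]{ZZ}, its Bismut and Chern derivatives agree in $(0,1)$ directions, so it is
holomorphic. A balanced {\em BTP} threefold of middle type has a cover of degree at
most two with a holomorphic vector field of unit length, by \cite[\S9.1]{ZZ}.
\end{proof}

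\section{The Fano case}\label{FANO}

We combine the volume formula with the standard way of deriving intersection
inequalities from Yau's theorem (see for example \cite{FX}).

\begin{proof}[{\bf Proof of Theorem \ref{fano}:}]
Let $H=c$. Since $g$ is balanced, $s=\hat s$ by \eqref{delta}, so $s=\frac12n(n+1)c$. By
(D), there is a K\"ahler form $\omega_0$ in the class $2\pi c_1(M)$ with
$\omega_0^n=\lambda^n\omega^n$ for a constant $\lambda>0$. Then
$\tr_g\,\omega_0\geq n\lambda$, with equality at a point only if $\omega_0=\lambda\omega$
there. As $\omega^{n-1}$ is closed and $\omega_0$ is cohomologous to $\Ric(\omega)$,
\[ n\lambda\int_M\omega^n\ \leq\ n\int_M\omega_0\wedge\omega^{n-1}
\ =\ n\int_M\Ric(\omega)\wedge\omega^{n-1}\ =\ \frac{n(n+1)c}{2}\int_M\omega^n . \]
Thus $0<\lambda\leq\frac12(n+1)c$, and equality forces $\omega_0=\lambda\omega$ on $M$. By
Theorem \ref{volume},
\[ c_1^n(M)=\Big(\frac{\lambda}{2\pi}\Big)^n\int_M\omega^n
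\ \leq\ (n+1)^n\Big(\frac{c}{4\pi}\Big)^n\int_M\omega^n
\ =\ (n+1)^n\binom{2n}{n}^{-1}s_n(M). \]
If equality holds, then $\omega=\omega_0/\lambda$ is K\"ahler. For $M=\mathbb{P}^n$ we
have $c_1^n=(n+1)^n$ and $s_n=\binom{2n}{n}$, so equality does hold. Then $g$ is a
K\"ahler metric of constant positive holomorphic sectional curvature, that is, a
Fubini--Study metric.
\end{proof}

\section{A sevenfold of zero holomorphic sectional curvature}\label{SEVEN}

Let $(\,,)$ be the standard inner product on $\mathbb{R}^8$, extended bilinearly to
$\C^8$. Let $J_1,\dots,J_7$ be anticommuting orthogonal complex structures on
$\mathbb{R}^8$, for instance the multiplications by imaginary octonion units. For each
real unit vector $e$, the vectors $J_ae$ form an orthonormal basis of $e^\perp$. We have
the orthogonal symmetric decomposition
\[ \Lambda^2\mathbb{R}^8=\mathfrak{so}(8)=\mathfrak k\oplus\mathfrak m,\qquad
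\mathfrak k=\mathrm{span}\{J_aJ_b\}_{a<b},\qquad \mathfrak m=\mathrm{span}\{J_a\}. \]
Here $\mathfrak k$ is the Lie algebra of $K=Spin(7)$, which acts transitively on the unit
sphere $S^7$. Let $G\subset SO(8,\C)$ be the connected subgroup whose Lie algebra is the
real form $\mathfrak k\oplus\sqrt{-1}\,\mathfrak m$. It is semisimple, with Cartan
decomposition $G=\exp(\sqrt{-1}\,\mathfrak m)\,K$. It acts on the complex sphere
\[ X=\{z\in\C^8 : (z,z)=1\}. \]

\begin{lemma}[cf. \cite{KY}]\label{transitive}
The action of $G$ on $X$ is transitive, with compact isotropy groups.
\end{lemma}

\begin{proof}
Each point of $X$ has the form $z=(\cosh t)\,e'+\sqrt{-1}\,(\sinh t)\,e''$ with $e',e''$
real and orthonormal. There is $J\in\mathfrak m$ with $J^2=-I$ and $Je'=e''$. Then
$z=\exp(\sqrt{-1}\,tJ)\,e'$, and transitivity follows since $K$ is transitive on $S^7$.
The point $z$ is real only if $t=0$, so the isotropy group of a real point is a closed
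subgroup of $K$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{example}:}]
Define linear forms on $\Lambda^2\C^8$ by $\ell_a(v\wedge w)=(J_av,w)$. Consider the
indefinite Hermitian form
\[ h(\beta,\beta)=2|\beta_{\mathfrak k}|^2-2|\beta_{\mathfrak m}|^2
=2|\beta|^2-\sum_a|\ell_a(\beta)|^2,\qquad\beta\in\Lambda^2\C^8 . \]
It is obtained from the invariant bilinear form of $\mathfrak{so}(8,\C)$ by composing
with the conjugation of the real form $\mathfrak k\oplus\sqrt{-1}\,\mathfrak m$. So it is
$G$-invariant. For $v,w\in T^{1,0}_zX=z^\perp$, put
\[ g(v,\overline w)=h(z\wedge v,\,z\wedge w). \]
At a real point $e$, the vectors $e\wedge J_ae$ are $h$-orthonormal. By Lemma
\ref{transitive}, $g$ is therefore a $G$-invariant Hermitian metric on $X$.

In local coordinates on $X$, let $F_k=z\wedge\partial_kz$. These holomorphic functions
span $z\wedge\C^8$, and $g_{k\bar\ell}=h(F_k,F_\ell)$. Denote by $\beta^\perp$ the
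component of $\beta$ that is $h$-orthogonal to $z\wedge\C^8$. Since
$\partial_iF_k\equiv\partial_iz\wedge\partial_kz$ modulo $z\wedge\C^8$, formula
\eqref{curv} gives
\[ R_{i\bar jk\bar\ell}
=-h\big((\partial_iz\wedge\partial_kz)^\perp,\ (\partial_jz\wedge\partial_\ell z)^\perp\big). \]
This is skew-symmetric in $i$ and $k$, so $H=0$.

At the real point $e$, for $\beta\in\Lambda^2T^{1,0}_eX$ we have
$h(\beta,e\wedge J_ae)=-\ell_a(\beta)$. Hence
\[ h(\beta^\perp,\beta^\perp)=2|\beta|^2-2\sum_a|\ell_a(\beta)|^2 . \]
The seven forms $\ell_a$ have a common non-zero kernel in the $21$-dimensional space
$\Lambda^2T^{1,0}_eX$, and the above expression is positive on the non-zero elements of
that kernel. So $R\neq0$.

By Borel's theorem \cite{Borel}, $G$ contains a torsion free cocompact lattice $\Gamma$.
By Lemma \ref{transitive}, it acts freely, properly and cocompactly on $X$. Then
$(\Gamma\backslash X,g)$ is the required sevenfold. Its products with flat complex tori
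give the examples in higher dimensions.
\end{proof}

\end{document}
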